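\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=0.9in]{geometry}

\def\calA{\mathcal{A}}
\def\calC{\mathcal{C}}
\def\calI{\mathcal{I}}
\def\bbR{\mathbb{R}}
\def\Ex{\mathbf{E}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\textbf{Proof:}}\rm}{\hfill $\Box$\rm\bigskip}

\title{The Complexity and Construction of Many Cells\\ in Arrangements of Hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ hyperplanes and $m$ points in $\bbR^d$, the many-cells problem asks for the cells of the arrangement that contain a point. Their worst-case total complexity has been known for $d=2$ and $d=3$ since the early 1990s. For $d\geq 4$, the best upper bound has been $O(m^{1/2}n^{d/2})$ up to logarithmic factors [Aronov, Matou\v{s}ek, and Sharir, 1994], which for most $m$ is a polynomial factor above the known constructions.

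For even $d$, we prove a bound of $O(m^{2/3}n^{d/2-1/3}+n^{d/2}\log n)$. For all $m\leq n^2$, it is tight apart from the logarithm in the second term. In particular, $n$ cells have worst-case complexity $\Theta(n^{d/2+1/3})$, which extends the planar $\Theta(n^{4/3})$ bound to every even dimension.

For odd $d$, we prove a bound of $O((m^{2/3}n^{(d-1)/2}+n^{(d+1)/2})\log n)$. It is tight up to the logarithm for $n\leq m\leq n^3$.

In addition, we improve the old bound by a polynomial factor for every $m=n^\mu$, except for the finitely many exponents $\mu$ at which $m^{1/2}n^{d/2}$ is attained. In the two ranges above, a randomized algorithm constructs the cells within the new bounds.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $H$ be a set of $n$ hyperplanes and $P$ a set of $m$ points in $\bbR^d$, where $d$ is a constant. We study the cells of the arrangement of $H$ that contain a point of $P$: how large they can be, and how fast they can be computed. The {\em complexity} of a cell is its number of faces of all dimensions. Let $K_d(m,n)$ be the largest total complexity of at most $m$ distinct cells in an arrangement of $n$ hyperplanes in $\bbR^d$.

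\paragraph{Low dimensions.}
In the plane, $K_2(m,n)=\Theta(m^{2/3}n^{2/3}+n)$ for $m\leq n^2$~\cite{CEGSW,EW}. After a long sequence of algorithms (e.g.,~\cite{AMSchw}), Wang came within a factor of $\log^{2/3}n$ of the optimal running time~\cite{Wang22}, and later obtained an optimal $O(m^{2/3}n^{2/3}+(m+n)\log n)$ time algorithm~\cite{Wang26}. In three dimensions, Agarwal and Aronov~\cite{AA}, improving on~\cite{EGS}, showed that $K_3(m,n)=\Theta(m^{2/3}n+n^2)$ for $n\leq m\leq n^3$. They also proved that $m$ cells in $\bbR^d$ have $O(m^{2/3}n^{d/3}+n^{d-1})$ facets.

\paragraph{Higher dimensions.}
For $d\geq 4$, the number of facets of a cell no longer determines its complexity, and even the size of the output has been unknown. Aronov, Matou\v{s}ek, and Sharir~\cite{AMS} proved $K_d(m,n)=O(m^{1/2}n^{d/2}\log^{(\lfloor d/2\rfloor-1)/2}n)$. Aronov and Sharir~\cite{AS} removed a factor of $\log^{1/2}n$, and we know of no later improvement. The value $m^{1/2}n^{d/2}$ is attained when $m$ is one of $n^d,n^{d-2},n^{d-4},\ldots$. Between these values the gap is polynomial. For example, $K_4(n,n)$ was only known to lie between $\Omega(n^{7/3})$ and $O(n^{5/2})$.

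For even $d$, we prove
\[
K_d(m,n)=O(m^{2/3}n^{d/2-1/3}+n^{d/2}\log n),
\]
and the bound drops to $O(n^{d/2})$ for $m\leq\sqrt n$. A product construction gives $\Omega(m^{2/3}n^{d/2-1/3}+n^{d/2})$ for $m\leq n^2$. Hence, $K_d(m,n)$ is determined up to a constant factor for all $m\leq n^2$ outside the window $\sqrt n<m<\sqrt n\log^{3/2}n$, and up to a logarithmic factor inside it. The old bound is improved by a factor of $n^{1/6}$ when $m=n$ and by a factor of $n^{1/4}$ when $m=\sqrt n$.

For odd $d$, we prove
\[
K_d(m,n)=O((m^{2/3}n^{(d-1)/2}+n^{(d+1)/2})\log n),
\]
which is tight up to the logarithm for $n\leq m\leq n^3$. (For $m\leq n$, the trivial bound $O(mn^{(d-1)/2})$ is tight.)

For arbitrary $m$, we show that $K_d(m,n)=O(m^{1/2}n^{d/2}/\lambda^{c})$. Here $c>0$ depends only on $d$, and $\lambda\geq1$ is the ratio between $m$ and the nearest of the values $n^d,n^{d-2},\ldots$ (with nonnegative exponent). Thus these are the only places where $m^{1/2}n^{d/2}$ is attained. We do not determine the exact exponents between these values when $m>n^2$ ($d$ even) or $m>n^3$ ($d$ odd).

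The planar proof~\cite{CEGSW} divides the problem by a cutting. Inside each triangle it uses Canham's observation~\cite{Canham} that two faces share $O(1)$ lines, and it pays for the faces sliced by the cutting with the zone theorem. In $\bbR^d$, the zone theorem allows $\Theta(n^{d-1})$ for a single slice, which is already more than the bound we want. Our main idea is to divide the cells without slicing any of them. We insert the input hyperplanes in random order and stop refining a region once it contains at most $g$ of the given cells. Within such a group, the cells use mostly different flats. The number of groups that a flat meets is controlled by the complexity of the crowded regions, of which there are only $O(m/g)$ at any time. This gives a recurrence that reduces $m$ and keeps $d$ fixed.

\paragraph{The construction problem.}
With the new bounds, random sampling in the style of~\cite{AMSchw,BDS,CS} computes the cells within the same bounds in expectation, for $d\geq4$ and $m\leq n^2$ ($d$ even) or $m\leq n^3$ ($d$ odd). For example, when $m=n$ and $d$ is even, the expected time is $O(n^{d/2+1/3})$, which is worst-case optimal.

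\paragraph{Outline.}
Section~\ref{sec:pre} sets up notation. Section~\ref{sec:rec} proves two recurrences, and Section~\ref{sec:bounds} derives the bounds from them. The algorithm is in Section~\ref{sec:algo}.

\section{Preliminaries}
\label{sec:pre}

Throughout, $k=\lfloor d/2\rfloor$, and the constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $d$.

Given $m$ cells, we clip them to a simplex large enough to meet all their faces, and then perturb all hyperplanes slightly into general position. No cell loses faces, because the face numbers of polytopes are lower semicontinuous~\cite{EGK}. After homogenizing, we arrive at the following setting, which we use until the end of Section~\ref{sec:bounds}.

\paragraph{Cells and the sets they use.}
Let $H$ be a set of linear forms on $\bbR^{d+1}$, any $d+1$ or fewer of which are linearly independent. For $R\subseteq H$, a {\em cell} of the arrangement $\calA(R)$ is a nonempty set of points on which every form of $R$ has a prescribed nonzero sign. The forms of $R\setminus\{h\}$ induce on the hyperplane $h=0$ an arrangement of the same kind, with $d-1$ in place of $d$.

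A cell $\sigma$ of $\calA(R)$ {\em uses} a set $I\subseteq R$, $|I|\leq d$, if there is a point $x$ at which the forms of $I$ vanish and the forms of $R\setminus I$ have the signs of $\sigma$. We call $x$ a {\em witness}. By linear independence, every subset of a used set is used. A {\em signed $i$-set} is a pair $(I,s)$ with $|I|=i$ and $s\in\{+,-\}^I$. A cell uses $(I,s)$ if it uses $I$ and its signs on $I$ are $s$.

Let $f_i(\sigma)$ be the number of $i$-sets used by $\sigma$, and let $|\sigma|=\sum_{i=0}^d f_i(\sigma)$. If $|R|>d$, then $\sigma$ is a cone over a simple $d$-polytope, and $f_i(\sigma)$ counts its faces of codimension $i$. In that case $|\sigma|=O(f_k(\sigma))$. Indeed, with respect to a generic direction, each vertex is the lowest or the highest vertex of some face of codimension $k$, and each vertex lies in $2^d$ faces~\cite{Seidel}. If $|R|\leq d$, the whole arrangement has constant size. Hence, for a family $\calC$ of distinct cells of $\calA(H)$,
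\begin{equation}\label{eq:total}
\sum_{C\in\calC}|C|=O(1+F_k),\qquad\text{where}\quad F_i=\sum_{C\in\calC}f_i(C).
\end{equation}

\paragraph{The function $T_d$.}
Let $T_d(m,n)$ be the maximum of $\sum_{C\in\calC}|C|$ when $|\calC|\leq m$ and $|H|\leq n$. Then $K_d(m,n)\leq T_d(m,n+d+1)$ and $T_d(1,n)=O(n^k)$. We extend $T_d$ to real $x\geq0$ by $T_d(x,n)=T_d(\lfloor x\rfloor,n)$ for $x\geq1$ and $T_d(x,n)=x\,T_d(1,n)$ for $x<1$. Splitting a family into subfamilies shows that, for every integer $M\geq0$ and every real $x>0$,
\begin{equation}\label{eq:subadd}
T_d(M,n)\leq(1+2M/x)\,T_d(x,n).
\end{equation}
Finally, $D_n$ denotes the set of powers of two $1,2,4,\ldots$ that are less than $2n$.

\section{Two recurrences}
\label{sec:rec}

In this section, $d\geq 2$, $|H|=n$, and $\calC$ is a nonempty family of at most $m$ distinct cells of $\calA(H)$. The right-hand sides of Lemmas~\ref{lem:first} and~\ref{lem:second} are nondecreasing in $n$, so both lemmas also hold when $|H|\leq n$.

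\subsection{What two cells can share}

The following lemma plays the role of Canham's observation. The inequality for subcomplexes of polytopes in its proof is due to Kalai~\cite{Kalai}; we include the short derivation.

\begin{lemma}\label{lem:share}
Let $d=2k$. There is a constant $\kappa$ such that, for any two distinct cells $C$ and $C'$ of $\calA(H)$, at most $\kappa f_{k-1}(C)$ signed $k$-sets are used by both.
\end{lemma}
\begin{proof}
Let $A\subset H$ be the set of forms that have the same sign on $C$ and $C'$, and fix $h\in H\setminus A$. We must bound the family $\calI$ of $k$-subsets of $A$ used by both cells. We may assume $\calI\neq\emptyset$, so $f_{k-1}(C)\geq1$. If $|A|<d$, then $|\calI|=O(1)$, so assume $|A|\geq d$.

Let $Q$ be the cell with the signs of $C$ in the arrangement that $A$ induces on $h=0$. It exists because a segment from $C$ to $C'$ crosses $h=0$. For $I\in\calI$, take witnesses $x$ for $C$ and $x'$ for $C'$. They lie strictly on opposite sides of $h=0$, and the point where the segment $xx'$ crosses $h=0$ witnesses that $Q$ uses $I$. The sets used by $Q$ form the boundary complex $\Sigma$ of a simplicial $(2k-1)$-polytope. Let $\Gamma\subseteq\Sigma$ consist of the members of $\calI$ and their subsets.

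Let $\bbR[\Sigma]$ be the face ring of $\Sigma$; the monomials supported on faces of $\Sigma$ form a basis of it. By the hard Lefschetz theorem for simplicial polytopes~\cite{Stanley}, there are elements $\theta_1,\ldots,\theta_{2k}$ of degree one such that multiplication by $\theta_{2k}$ is a bijection from degree $k-1$ to degree $k$ in $\bbR[\Sigma]/(\theta_1,\ldots,\theta_{2k-1})$. Thus $\bbR[\Sigma]_k=\sum_{l=1}^{2k}\theta_l\,\bbR[\Sigma]_{k-1}$. The same identity holds in the quotient ring $\bbR[\Gamma]$, and therefore
\[
|\calI|\leq\dim\bbR[\Gamma]_k\leq 2k\cdot\dim\bbR[\Gamma]_{k-1}.
\]
Each monomial of degree $k-1$ in $\bbR[\Gamma]$ is supported inside a $(k-1)$-set of $\Gamma$. Each such set supports at most $4^k$ of these monomials and is used by $C$. Hence $|\calI|\leq 2k\,4^kf_{k-1}(C)$.
\end{proof}

\begin{lemma}\label{lem:few}
If $d=2k$ and $m\leq\sqrt n$, then $T_d(m,n)=O(n^k)$.
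\end{lemma}
\begin{proof}
A signed $k$-set used by $\mu$ cells contributes $\mu\leq1+\binom\mu2$ to $F_k$. By Lemma~\ref{lem:share}, $F_k\leq2^k\binom nk+\kappa mF_{k-1}=O(n^k+m^2n^{k-1})$. Now apply~\eqref{eq:total}.
\end{proof}

\subsection{Dividing the cells into groups}
\label{sec:groups}

Fix a real number $g\geq1$. Let $h_1,\ldots,h_n$ be a uniformly random order of $H$, and let $R_t=\{h_1,\ldots,h_t\}$. The cells of $\calA(R_0),\ldots,\calA(R_n)$ form a tree under inclusion, with one level for each $t$, in which every node has at most two children. The {\em weight} of a cell of a subarrangement is the number of cells of $\calC$ that it contains. For each $C\in\calC$, we walk from the root towards $C$ and stop at the first node of weight at most $g$. The cells of $\calC$ that stop at the same node form a {\em group}. The groups partition $\calC$, and each has at most $g$ members.

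For a signed $i$-set $(I,s)$ with $i\leq k$, let $Z(I,s)$ be the number of groups containing a cell that uses $(I,s)$. A {\em fork} for $(I,s)$ at time $t$ is a cell $\sigma$ of $\calA(R_{t-1})$ of weight more than $g$ that contains two cells of $\calC$ which both use $(I,s)$ and lie on opposite sides of $h_t$.

\begin{lemma}\label{lem:fork}
$Z(I,s)$ is at most one plus the total number of forks for $(I,s)$. If $\sigma$ is a fork at time $t$, then $h_t\notin I$, and there is a point at which the forms of $I\cup\{h_t\}$ vanish and the forms of $R_{t-1}\setminus I$ have the signs of $\sigma$.
\end{lemma}
\begin{proof}
The paths from the root to the groups counted by $Z(I,s)$ form a subtree with $Z(I,s)$ leaves. Every node with two children in this subtree is a fork, which proves the first statement. The two cells in the definition of a fork agree on $I$ and disagree on $h_t$, so $h_t\notin I$. The required point is where the segment joining their witnesses for $I$ crosses $h_t=0$.
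\end{proof}

We will count forks on average over $I$. For $1\leq r\leq n-i$, let $h^{(r)}$ be the $r$-th element of $H\setminus I$ in the random order, and let $S_r=I\cup\{h^{(1)},\ldots,h^{(r)}\}$. Forks occur only at times $t$ with $h_t=h^{(r)}$ for some $r$, and then $R_t\cup I=S_r$. By symmetry, we have the following.

\begin{quote}
$(*)$ If $I$ is a uniformly random $i$-set, independent of the order, then $(S_r,h^{(r)},I)$ is uniformly distributed over the triples $(S,h,I)$ with $|S|=r+i$, $h\in S$, $I\subseteq S\setminus\{h\}$, and $|I|=i$.
\end{quote}

\subsection{The first recurrence}

The first recurrence lowers the dimension. It is a form of the deletion argument behind the zone theorem~\cite{ESS} and the earlier bounds~\cite{AMS,AS}.

\begin{lemma}\label{lem:first}
For $0\leq i\leq k$,
\[
F_i=O\Big(n^i+n^i\sum_{u\in D_n}u^{1-i}\,T_{d-1}(m/u,u)\Big).
\]
\end{lemma}
\begin{proof}
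Take $g=1$. Every group is then a single cell, so $F_i=\sum_{(I,s)}Z(I,s)$.

Let $h\in S\subseteq H$, and suppose that two cells of $\calA(S)$ of positive weight differ only in the sign of $h$. The cell between them, in the arrangement induced on $h=0$, is called a {\em wall} of $(S,h)$. Let $M(S,h)$ be the number of walls, and let $M_t=M(R_t,h_t)$. The number of cells of positive weight grows by exactly $M_t$ when $h_t$ is inserted. Hence $\sum_tM_t\leq m$.

Consider a fork for $(I,s)$ at the time $h^{(r)}$ is inserted. Its two cells of $\calC$ agree on $S_r\setminus\{h^{(r)}\}$, so they define a wall of $(S_r,h^{(r)})$. This wall uses $I$ by Lemma~\ref{lem:fork}, and different forks at that time give different walls. Put $t=r+i$. The walls of a pair $(S,h)$ with $|S|=t$ have total complexity at most $T_{d-1}(M(S,h),t)$. By $(*)$, the pair $(S_r,h^{(r)})$ is distributed like $(R_t,h_t)$, and $I$ is a uniform $i$-subset of the other $t-1$ forms. Therefore
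\[
F_i\leq2^i\binom ni\left(1+\sum_{t=i+1}^n\frac{\Ex\,T_{d-1}(M_t,t)}{\binom{t-1}{i}}\right).
\]
For $u\in D_n$, consider the terms with $u/2<t\leq u$. Their denominators are $\Omega(u^i)$. By~\eqref{eq:subadd} with $x=m/u$, their numerators add up to at most
\[
\Ex\sum_{u/2<t\leq u}(1+2uM_t/m)\,T_{d-1}(m/u,u)\leq3u\,T_{d-1}(m/u,u).
\]
Summing over $u$ proves the lemma.
\end{proof}

\subsection{The second recurrence}

The second recurrence lowers the number of cells. It is the source of all our improvements.

\begin{lemma}\label{lem:second}
Let $d=2k$ and $|H|>d$. Define
\[
g=\max\Big\{1,\frac{F_k}{2\kappa F_{k-1}}\Big\}\qquad\text{and}\qquad m'=\Big\lfloor\frac{2^{k+1}m}{g}\Big\rfloor.
\]
Then
\[
F_k=O\Big(n^k+n^k\sum_{u\in D_n}\frac{T_d(m',u)}{u^k}\Big).
\]
\end{lemma}
\begin{proof}
Form the groups with this value of $g$, and let $Z=\sum Z(I,s)$, summed over all signed $k$-sets. We first show that $F_k\leq2Z$ for every order of $H$. If $g=1$, then $F_k=Z$. Otherwise, we apply the inequality $\mu\leq1+\binom\mu2$ to each signed $k$-set within each group in which it is used. Every cell has fewer than $g$ other cells in its group, so Lemma~\ref{lem:share} gives
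\[
F_k\leq Z+\kappa gF_{k-1}=Z+F_k/2.
\]

It remains to bound $\Ex Z$. Call a cell of a subarrangement {\em heavy} if its weight exceeds $g/2^{k+1}$. Each subarrangement has at most $m'$ heavy cells.

Let $\sigma$ be a fork for $(I,s)$ at the time $h^{(r)}$ is inserted, and put $J=I\cup\{h^{(r)}\}$. The forms of $J$ divide $\sigma$ into at most $2^{k+1}$ cells of $\calA(S_r)$. All of them have the signs of $\sigma$ on $S_r\setminus J$, so the point given by Lemma~\ref{lem:fork} witnesses that all of them use $J$. Since $\sigma$ has weight more than $g$, one of them is heavy. Different forks at that time are disjoint. Hence, their number is at most the number of heavy cells of $\calA(S_r)$ that use $J$.

Put $t=r+k$. The heavy cells of $\calA(S_r)$ have total complexity at most $T_d(m',t)$. By $(*)$, given $S_r$, the set $J$ is a uniform $(k+1)$-subset of $S_r$. Lemma~\ref{lem:fork} thus yields
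\[
\Ex Z\leq2^k\binom nk\left(1+\sum_{t=k+1}^n\frac{T_d(m',t)}{\binom t{k+1}}\right).
\]
For $u\in D_n$, the terms with $u/2<t\leq u$ add up to $O(T_d(m',u)/u^k)$.
\end{proof}

\section{The complexity of many cells}
\label{sec:bounds}

We first prove the bound for arbitrary $m$. We then feed it back into Lemma~\ref{lem:second} to obtain the tight bounds.

\subsection{The first bound}

Let $E_d=\{d,d-2,\ldots,d-2k\}$. For $y>0$, let $w(y)=\min\{y,1/y\}$. Define
\[
\omega_d(m,n)=\max_{e\in E_d}w(m/n^e).
\]
This is the reciprocal of the ratio $\lambda$ in Section~\ref{sec:intro}.

\begin{lemma}\label{lem:decay}
For every $d\geq1$ there is a constant $c\in(0,1/2]$ such that, for all real $m>0$ and all $n\geq1$,
\[
T_d(m,n)=O\big(m^{1/2}n^{d/2}\,\omega_d(m,n)^c\big).
\]
\end{lemma}
\begin{proof}
If $m<1$, then $T_d(m,n)=O(mn^k)$ and $mn^k=m^{1/2}n^{d/2}(m/n^{d-2k})^{1/2}$, so the bound holds for every $c\leq1/2$. For such $c$, the right-hand side is nondecreasing in $m$. Hence we may assume that $m$ is a positive integer.

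We use induction on $d$. For $d=1$, we have $T_1(m,n)=O(\min\{m,n\})$, which is the claim with $c=1/2$. Let $d\geq2$, and assume the claim in dimension $d-1$ with exponent $c$. By decreasing $c$, we may assume $c\leq1/(4d)$. Write $U=m^{1/2}n^{d/2}$ and $\omega=\omega_d(m,n)$.

\medskip\noindent{\em Faces of codimension $i<d/2$.}
If $e\in E_{d-1}$, then $e+1\in E_d$. Hence, for $u\in D_n$,
\[
\omega_{d-1}(m/u,u)\leq\omega_d(m,u)=O((n/u)^d\,\omega).
\]
By the induction hypothesis, and since $d/2-i\geq1/2$ and $cd\leq1/4$,
\[
n^iu^{1-i}\,T_{d-1}(m/u,u)=O\big(U(u/n)^{d/2-i}(n/u)^{cd}\omega^c\big)=O\big(U\omega^c(u/n)^{1/4}\big).
\]
These terms form a geometric series over $u\in D_n$. Also, $\omega\geq1/(mn)$, so $n^i\leq n^{(d-1)/2}\leq U\omega^c$. Lemma~\ref{lem:first} now gives
\begin{equation}\label{eq:low}
F_i=O(U\omega^c)\qquad\text{for all }i<d/2.
\end{equation}
If $d$ is odd, then $k<d/2$, and the claim follows from~\eqref{eq:total}.

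\medskip\noindent{\em Even $d$.}
Let $b=c/5$. We prove by induction on $m$ that $T_d(m,n)\leq AU\omega^b$ for all $n$, where $A$ is a sufficiently large constant. The hidden constants below do not depend on $A$. Since $0\in E_d$, we have $\omega\geq1/m$, and thus $n^k\leq U\omega^b$. By Lemma~\ref{lem:few}, we may therefore assume $n<m^2$. This also disposes of the base case $m=1$.

Suppose that a family $\calC$ of at most $m$ cells, in an arrangement of at most $n$ forms, has total complexity greater than $AU\omega^b$. For large $A$, this forces $|H|>d$ and, by~\eqref{eq:total}, $F_k=\Omega(AU\omega^b)$. Comparing with~\eqref{eq:low} for $i=k-1$, we see that the number $g$ of Lemma~\ref{lem:second} satisfies
\begin{equation}\label{eq:g}
g=\Omega(A\,\omega^{-4b}).
\end{equation}
In particular, $m'<m$ when $A$ is large.

We now bound the sum in Lemma~\ref{lem:second}. It is zero if $m'=0$, so let $m'\geq1$. For each $e\geq1$, the numbers $w(m'/u^e)^b$, $u\in D_n$, decay geometrically on both sides of their maximum, so their sum is $O(1)$. For $e=0$, their sum is $|D_n|\,m'^{-b}$, and $|D_n|=O(\log m)$ because $n<m^2$. By the induction hypothesis for $m'$,
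\begin{align*}
\sum_{u\in D_n}\frac{T_d(m',u)}{u^k}&=O\big(A\,m'^{1/2}+A\,m'^{1/2-b}\log m\big)\\
&=O\big(A\,m^{1/2}g^{-1/2}+A\,m^{1/2}g^{-1/2+b}\cdot m^{-b}\log m\big)=O\big(A\,m^{1/2}g^{-1/4}\big).
\end{align*}
By Lemma~\ref{lem:second} and~\eqref{eq:g},
\[
F_k=O(n^k+AUg^{-1/4})=O(A^{3/4}U\omega^b).
\]
For large $A$, this contradicts $F_k=\Omega(AU\omega^b)$. Hence the claim holds in dimension $d$ with exponent $b$.
\end{proof}

Replacing $n$ by $n+d+1$ changes the bound by a constant factor, so we obtain the following.

\begin{theorem}\label{theo:all}
For every $d$ there is a constant $c>0$ such that $K_d(m,n)=O(m^{1/2}n^{d/2}/\lambda^c)$, where $\lambda=\min_{e\in E_d}\max\{m/n^e,n^e/m\}$.
\end{theorem}

\subsection{The second bound}

In this subsection, $n\geq2$.

\begin{lemma}\label{lem:cubic}
Let $d=2k$. Every family of at most $m$ cells in an arrangement of at most $n$ forms satisfies
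\[
F_k=O\big((m\,F_{k-1}\,n^d)^{1/3}+n^k\log n\big).
\]
\end{lemma}
\begin{proof}
We may assume that the family is nonempty and $|H|>d$. Apply Lemma~\ref{lem:second}. If $m'=0$, then $F_k=O(n^k)$, so let $m'\geq1$.

By Lemma~\ref{lem:few}, each term of the sum with $u\geq m'^2$ is $O(1)$. These terms contribute $O(\log n)$. There are only $O(\log(2m'))$ terms with $u<m'^2$. By Lemma~\ref{lem:decay} and the geometric decay noted in its proof, they contribute
\[
O\big(m'^{1/2}+m'^{1/2-c}\log(2m')\big)=O(m'^{1/2}).
\]
Since $m'=O(mF_{k-1}/F_k)$, we get
\[
F_k=O\big(n^k\log n+n^k(mF_{k-1}/F_k)^{1/2}\big).
\]
Thus either $F_k=O(n^k\log n)$ or $F_k^3=O(mF_{k-1}n^{2k})$.
\end{proof}

Trivially, $F_{k-1}\leq mn^{k-1}$. Hence Lemma~\ref{lem:cubic} and~\eqref{eq:total} give
\begin{equation}\label{eq:even}
T_{2k}(m,n)=O(m^{2/3}n^{k-1/3}+n^k\log n).
\end{equation}
This also holds for real $m<1$. For $d=2k+1$ and $u\in D_n$, it implies
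\[
u^{1-k}\,T_{2k}(m/u,u)=O(m^{2/3}+u\log(2u)).
\]
Lemma~\ref{lem:first} with $i=k$ then gives
\begin{equation}\label{eq:odd}
T_{2k+1}(m,n)=O((m^{2/3}n^k+n^{k+1})\log n).
\end{equation}

\paragraph{Lower bounds.}
The matching constructions are Cartesian products, and we claim no novelty for them (see also~\cite{AMS}). Every factor has $n'=\lfloor n/d\rfloor$ hyperplanes. The cells of a product of arrangements are the products of their cells, and complexities multiply. We use three kinds of factors:
\begin{itemize}
\item[(a)] the side lines of a convex $n'$-gon, with that one cell;
\item[(b)] a line arrangement with at most $m_0\leq n^2$ faces of total complexity $\Omega(m_0^{2/3}n^{2/3}+n)$~\cite{EW};
\item[(c)] $n'$ points on a line, with $n'$ of the intervals.
\end{itemize}

For $d=2k$ and $m\leq n^2$, take $k-1$ copies of (a) and one copy of (b) with $m_0=m$. This gives $\Omega(m^{2/3}n^{k-1/3}+n^k)$. For $d=2k+1$ and $n\leq m\leq n^3$, take $m_0=\lfloor m/n\rfloor$ instead and add one copy of (c). This gives $\Omega(m^{2/3}n^k+n^{k+1})$. Finally, for $m=n^e$ with $e\in E_d$, take $(d-e)/2$ copies of (a) and $e$ copies of (c). This gives $\Omega(m^{1/2}n^{d/2})$, so Theorem~\ref{theo:all} is tight at these values.

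Together with~\eqref{eq:even}, \eqref{eq:odd}, and Lemma~\ref{lem:few}, this proves our main results.

\begin{theorem}\label{theo:even}
For every even $d$, $K_d(m,n)=O(m^{2/3}n^{d/2-1/3}+n^{d/2}\log n)$. Moreover,
\[
K_d(m,n)=\begin{cases}\Theta(n^{d/2})&\text{if }1\leq m\leq\sqrt n,\\[2pt]
\Theta(m^{2/3}n^{d/2-1/3})&\text{if }\sqrt n\log^{3/2}n\leq m\leq n^2.\end{cases}
\]
\end{theorem}

\begin{theorem}\label{theo:odd}
For every odd $d\geq3$, $K_d(m,n)=O((m^{2/3}n^{(d-1)/2}+n^{(d+1)/2})\log n)$. For $n\leq m\leq n^3$, this is tight up to the factor $\log n$.
\end{theorem}

\paragraph{Remark.}
Lemma~\ref{lem:cubic} also gives explicit exponents for larger $m$. For $d=4$, the facet bound $F_1=O(m^{2/3}n^{4/3}+n^3)$ of~\cite{AA} yields
\[
K_4(m,n)=O(m^{5/9}n^{16/9}+m^{1/3}n^{7/3}).
\]
This improves on $O(m^{1/2}n^2)$ throughout $n^2<m<n^4$. The best lower bound we know in this range is $\Omega(m^{2/3}n^{4/3}+n^3)$, and closing the gap remains open.

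\section{Computing many cells}
\label{sec:algo}

We return to affine hyperplanes. Let $d\geq4$, let $H$ be a set of $n$ hyperplanes in general position in $\bbR^d$, and let $P$ be a set of $m$ points, none on a hyperplane of $H$. A cell is {\em nonempty} if it contains a point of $P$. We work on the real RAM, and we enclose everything in a large symbolic simplex whose facets belong to every sample.

Let $B(m,t)$ denote the upper bound of Theorem~\ref{theo:even} or Theorem~\ref{theo:odd} for $t$ hyperplanes, with $\log(t+2)$ as the logarithm. Since $d\geq4$, the ratio $B(m,t)/t$ increases at least as fast as $t^{2/3}$. The algorithm follows the known sampling scheme~\cite{AMSchw,BDS}; the new ingredient is the value of $B$.

\paragraph{Triangulations.}
The {\em bottom-vertex triangulation} of a polytope joins its lowest vertex to the recursively triangulated facets that do not contain that vertex. For a simple polytope, its size is linear in the number of vertices. For a simplex $\Delta$ of such a triangulation, let $D(\Delta)$ be the set of the $O(1)$ hyperplanes through its vertices. Let $H_\Delta$, its {\em conflict list}, be the set of hyperplanes that cross its interior. Then $\Delta$ appears in the triangulation of a cell of $\calA(R)$ if and only if $D(\Delta)\subseteq R$ and $H_\Delta\cap R=\emptyset$~\cite{Clarkson}. Let $\Xi(R)$ be the set of simplices of the nonempty cells of $\calA(R)$.

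The next lemma is the exponential decay lemma of~\cite{AMSchw}, stated for our setting.

\begin{lemma}\label{lem:moment}
Let $R$ contain each hyperplane of $H$ independently with probability $p$, where $1/(2n)\leq p\leq1$. For every constant $q$,
\[
\Ex\sum_{\Delta\in\Xi(R)}(1+p|H_\Delta|)^q=O(B(m,pn)).
\]
\end{lemma}
\begin{proof}
We have $\Pr[\Delta\in\Xi(R)]=p^{|D(\Delta)|}(1-p)^{|H_\Delta|}\pi_\Delta(p)$, where $\pi_\Delta(p)$ is the conditional probability that the cell containing $\Delta$ is nonempty. Removing hyperplanes only enlarges that cell, so $\pi_\Delta(p)\leq\pi_\Delta(p/2)$. Hence, for a sample $R''$ of rate $p/2$,
\[
\Pr[\Delta\in\Xi(R)]=O\big(e^{-p|H_\Delta|/2}\,\Pr[\Delta\in\Xi(R'')]\big).
\]
The expected sum is therefore $O(\Ex|\Xi(R'')|)$. This is $O(B(m,pn))$ by Theorems~\ref{theo:even} and~\ref{theo:odd} and the moment bounds for the binomial distribution.
\end{proof}

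\paragraph{The algorithm.}
By repeated random halving of $H$, we obtain nested samples of rates $2^{-\lceil\log n\rceil},\ldots,1/2,1$. For each sample $R$ in turn, we compute $\Xi(R)$, its conflict lists, and the simplex containing each point of $P$. For the smallest sample, brute force takes $O(m+n)$ expected time.

Consider the step from a sample $R$ of rate $p$ to the next sample $R'$. For $\Delta\in\Xi(R)$, let $b_\Delta=|H_\Delta\cap R'|$.

\begin{enumerate}
\item Inside each $\Delta$, we construct the arrangement of the $b_\Delta$ new hyperplanes, and call its cells {\em pieces}. We glue pieces across the common facets of simplices of the same cell, matching faces by hashing their constant-size labels. The connected components are the cells of $\calA(R')$ that lie in nonempty cells of $\calA(R)$. The vertices of such a cell are the vertices of its pieces that lie on $d$ hyperplanes, and these $d$-sets determine its face lattice. We also store the sign vectors of the pieces of $\Delta$ in a trie. This step takes $O(\sum_\Delta(1+b_\Delta)^{d+1})$ expected time.

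\item We find the piece of each point of $P$ with the trie of its simplex. We keep the cells that receive a point and triangulate them, which gives $\Xi(R')$. To locate a point in the new triangulation, we shoot a ray from the lowest vertex of its cell through the point, find the facet that is hit by scanning $R'$, and recurse in that facet. Apart from triangulating, which takes linear time, this step takes $O(1+|R'|)$ time per point.

\item For each $\Delta\in\Xi(R)$, we test every hyperplane of $H_\Delta$ against every edge of a piece in $\Delta$. A hyperplane that crosses a new cell crosses one of its edges, and that edge is a union of edges of pieces. So we find a crossed edge in every new cell that the hyperplane crosses. The simplices of the cell crossed by the hyperplane are connected through their facets, so a graph search from that edge reports them all. This step takes $O(\sum_\Delta(1+b_\Delta)^d|H_\Delta|)$ time, plus the total size of the new conflict lists.
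\end{enumerate}

Given $R$, each remaining hyperplane belongs to $R'$ independently with probability at most $2p$. Thus $\Ex(1+b_\Delta)^q=O((1+p|H_\Delta|)^q)$ for every constant $q$. By Lemma~\ref{lem:moment}, the step from $R$ to $R'$ takes $O(B(m,pn)/p+mpn)$ expected time. Both terms grow geometrically with $p$, so the total is $O(B(m,n)+mn)$. The term $mn$ is $O(B(m,n))$ when $d$ is even and $m\leq n^2$, and also when $d$ is odd and $m\leq n^3$. We have proved the following.

\begin{theorem}\label{theo:algo}
Let $d\geq4$. Given $n$ hyperplanes in general position and $m$ points in $\bbR^d$, the cells of the arrangement that contain a point can be computed in expected time
\begin{itemize}
\item $O(m^{2/3}n^{d/2-1/3}+n^{d/2}\log n)$, if $d$ is even and $m\leq n^2$;
\item $O((m^{2/3}n^{(d-1)/2}+n^{(d+1)/2})\log n)$, if $d$ is odd and $m\leq n^3$.
\end{itemize}
\end{theorem}

\paragraph{Remark.}
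The constructions of Section~\ref{sec:bounds} can be perturbed into general position without losing faces. Hence the first running time is worst-case optimal for $\sqrt n\log^{3/2}n\leq m\leq n^2$, and the second is within a factor of $\log n$ of optimal for $n\leq m\leq n^3$.

\footnotesize
\begin{thebibliography}{99}

\bibitem{AA} P.~K. Agarwal and B.~Aronov. Counting facets and incidences. {\em Discrete Comput. Geom.}, 7:359--369, 1992.

\bibitem{AMSchw} P.~K. Agarwal, J.~Matou\v{s}ek, and O.~Schwarzkopf. Computing many faces in arrangements of lines and segments. {\em SIAM J. Comput.}, 27:491--505, 1998.

\bibitem{AMS} B.~Aronov, J.~Matou\v{s}ek, and M.~Sharir. On the sum of squares of cell complexities in hyperplane arrangements. {\em J. Combin. Theory Ser. A}, 65:311--321, 1994.

\bibitem{AS} B.~Aronov and M.~Sharir. Cell complexities in hyperplane arrangements. {\em Discrete Comput. Geom.}, 32:107--115, 2004.

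\bibitem{BDS} M.~de Berg, K.~Dobrindt, and O.~Schwarzkopf. On lazy randomized incremental construction. {\em Discrete Comput. Geom.}, 14:261--286, 1995.

\bibitem{Canham} R.~J. Canham. A theorem on arrangements of lines in the plane. {\em Israel J. Math.}, 7:393--397, 1969.

\bibitem{Clarkson} K.~L. Clarkson. A randomized algorithm for closest-point queries. {\em SIAM J. Comput.}, 17:830--847, 1988.

\bibitem{CEGSW} K.~L. Clarkson, H.~Edelsbrunner, L.~J. Guibas, M.~Sharir, and E.~Welzl. Combinatorial complexity bounds for arrangements of curves and spheres. {\em Discrete Comput. Geom.}, 5:99--160, 1990.

\bibitem{CS} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. {\em Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{EGS} H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir. The complexity of many cells in arrangements of planes and related problems. {\em Discrete Comput. Geom.}, 5:197--216, 1990.

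\bibitem{ESS} H.~Edelsbrunner, R.~Seidel, and M.~Sharir. On the zone theorem for hyperplane arrangements. {\em SIAM J. Comput.}, 22:418--429, 1993.

\bibitem{EW} H.~Edelsbrunner and E.~Welzl. On the maximal number of edges of many faces in an arrangement. {\em J. Combin. Theory Ser. A}, 41:159--166, 1986.

\bibitem{EGK} H.~G. Eggleston, B.~Gr\"unbaum, and V.~Klee. Some semicontinuity theorems for convex polytopes and cell-complexes. {\em Comment. Math. Helv.}, 39:165--188, 1964.

\bibitem{Kalai} G.~Kalai. The diameter of graphs of convex polytopes and $f$-vector theory. In {\em Applied Geometry and Discrete Mathematics: The Victor Klee Festschrift}, pages 387--411. AMS, 1991.

\bibitem{Seidel} R.~Seidel. The upper bound theorem for polytopes: an easy proof of its asymptotic version. {\em Comput. Geom.}, 5:115--116, 1995.

\bibitem{Stanley} R.~P. Stanley. The number of faces of a simplicial convex polytope. {\em Adv. Math.}, 35:236--238, 1980.

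\bibitem{Wang22} H.~Wang. Constructing many faces in arrangements of lines and segments. In {\em Proc. SODA}, 2022. arXiv:2110.08669.

\bibitem{Wang26} H.~Wang. An optimal algorithm for computing many faces in line arrangements. In {\em Proc. SoCG}, 2026. arXiv:2603.04863.

\end{thebibliography}
\end{document}
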